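\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Nm}{{\rm N}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
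\newcommand{\bn}{\mathbf n}
\newcommand{\bw}{\mathbf w}
\newcommand{\one}{\mathbb I}
\newcommand{\ep}{\varepsilon}
\newcommand{\js}[2]{\left(\frac{#1}{#2}\right)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Hecke eigenvalues at the primes $a^2+b^4$]{On Hecke eigenvalues and Frobenius classes at the primes of the form $a^2+b^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N32, 11F30, 11R45}

\begin{document}

\begin{abstract}
We prove that the Hecke eigenvalues of an elliptic newform without complex multiplication by $\Q(i)$ have mean value zero on the Friedlander--Iwaniec primes $a^2+b^4$. We deduce a Chebotarev density theorem for these primes in extensions of dihedral type. In particular, for every $n\geq 1$, a positive proportion of them are also of the form $u^2+nv^2$.
\end{abstract}

\maketitle
\tableofcontents

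\section{Introduction}
The aim of this article is to prove a prime number theorem for cusp forms on $\GL(2)$ along the primes $a^2+b^4$. As a consequence, we determine how these primes split in a class of non-abelian number fields. Let $\cP(x)$ be the set of pairs $(a,b)$ of positive integers such that $a^2+b^4$ is a prime not exceeding $x$. By the theorem of Friedlander and Iwaniec \cite[Theorem 1]{FI},
\begin{equation}\label{E:FI}
\#\cP(x)\sim\frac4\pi\int_0^1(1-t^4)^{1/2}dt\cdot\frac{x^{3/4}}{\log x}.
\end{equation}
Only $O(x^{1/2})$ primes come from more than one pair, so we may count either pairs or primes. Put $K=\Q(i)$. For a cuspidal automorphic representation $\pi$ of $\GL_2(\A_K)$ with unitary central character, we write $\lambda_\pi$ for the Dirichlet coefficients of $L(s,\pi)$. The following is the main theorem.

\begin{thma}[Cor.~\ref{C:A}]
Suppose that $\pi$ is tempered at all finite places. Then
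\[
\sum_{(a,b)\in\cP(x)}\lambda_\pi(a+ib^2)=o\bigl(\#\cP(x)\bigr).
\]
In particular, let $f$ be a cuspidal elliptic newform of any weight $k\geq1$, level and character, without complex multiplication by $\Q(i)$. Then its normalized Hecke eigenvalues satisfy
\[
\sum_{(a,b)\in\cP(x)}\lambda_f(a^2+b^4)=o\bigl(\#\cP(x)\bigr).
\]
\end{thma}

\begin{Remark}
Friedlander and Iwaniec remark in \cite[\S1]{FI} that their proof allows $a$ and $b$ to be restricted to arithmetic progressions, and Milovic \cite{Mil} carried this out for the moduli $16$ and $4$. Such refinements concern $\GL(1)$ over $K$. Heath-Brown and Li \cite{HL}, Xiao \cite{Xi} and Merikoski \cite{Me} extended \eqref{E:FI} by changing the sequence. As far as we know, no case of Theorem A was known, and no non-abelian splitting law had been established for the primes $a^2+b^4$.
\end{Remark}

Baier and Zhao \cite{BZ} obtained cancellation of $\lambda_f(p)$ on another thin set, the Piatetski-Shapiro primes, which are detected by archimedean exponential sums. Without the condition of primality, Hecke eigenvalues were summed along quadratic polynomials by Blomer \cite{Bl} and by Templier and Tsimerman \cite{TT}; Nelson \cite{Ne} studies such sums together with restrictions of base change forms. More recently, Woo \cite{Wo} bounded sums of $|\lambda_f|$ along general polynomials. These results do not isolate the prime values of a polynomial.

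When applied to dihedral representations, Theorem A gives equidistribution statements. Here densities are taken relative to the set of all primes $a^2+b^4$.

\begin{thmb}[Cor.~\ref{C:B}]\noindent
\begin{itemize}
\item[(1)] For every integer $n\geq1$, the primes $a^2+b^4$ of the form $u^2+nv^2$ have a positive density.
\item[(2)] In a cubic field whose discriminant is not of the form $\pm m^2$ or $\pm2m^2$, the primes $a^2+b^4$ which are totally split, partially split and inert have densities $1/6$, $1/2$ and $1/3$.
\item[(3)] Let $E/\Q$ be an elliptic curve with complex multiplication by a field other than $\Q(i)$ and $\Q(\sqrt{-2})$. As $p$ runs over the primes $a^2+b^4$, the numbers $a_p(E)/2\sqrt p$ are equidistributed in $[-1,1]$ for the measure $\frac12\delta_0+\frac{dt}{2\pi\sqrt{1-t^2}}$.
\end{itemize}
\end{thmb}

Parts (1) and (2) are instances of a Chebotarev theorem for all Galois groups over $K$ having an abelian subgroup of index at most two (Corollary \ref{C:Cheb}). For forms without complex multiplication we obtain only the mean value. We do not prove the Sato--Tate law, or sign changes, for them.

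We explain the proof of Theorem A. Over $K$, a sieve reduces it to linear and bilinear forms in the condition that $\Im(zw)$ is a square. The method of \cite{FI} treats bilinear forms with $x^{1/4+\eta}\leq|z|^2\leq x^{1/2-\eta}$, provided that the coefficients do not correlate with the \emph{spin} $\sigma(r+is)=(s/|r|)$. Two things are therefore needed. The first is a level of distribution beyond $x^{1/4}$ for the sequence $\lambda_\pi(a+ib^2)$. We reach $x^{9/32}$ by the circle method, Voronoi summation over $K$ and the quadratic large sieve. The second is cancellation in $\sum\lambda_\pi(w)\sigma(w)$, for which no $L$-function is available. We deduce it from the first. Indeed, under congruence conditions modulo $8$ we have $\sigma(w)=\pm\sigma(z)$ whenever $\Im(zw)$ is a square, and most $w$ have many such partners $z$ as soon as $|z|^2>x^{1/4+\eta}$. Hence the spin can be moved from $w$ to the modulus $z$, where it does no harm.

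The sections are arranged in the following way. In \S2 we fix the notation and record the properties of the spin. Linear forms are estimated in \S3 and applied to sums of spins in \S4. In \S5 and \S6 we prove the bilinear estimate. There we follow the plan of \cite[\S\S5--17]{FI}, but give complete proofs, as we need general coefficients. The sieve is carried out in \S7, and Theorems A and B are deduced in \S8.

\section{Gaussian integers with square imaginary part}
This section collects the conventions and the elementary facts used later.

\subsection{Notation and assumptions}\label{SS:notation}
Let $\cO=\Z[i]$. An element of $\cO$ is \emph{primitive} if its real and imaginary parts are coprime. Arithmetic functions are defined on the non-zero ideals of $\cO$, and are also regarded as functions on $\cO\smallsetminus\{0\}$. We write $*$ for convolution and $\tau$ for the divisor function. By $[f]_{\leq U}$ and $[f]_{>U}$ we denote the restrictions of $f$ to ideals of norm $\leq U$ and $>U$. If $\ell(\cO)=0$, we put $e^{\ell}=\sum_k\ell^{*k}/k!$.

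Throughout, $X$ is large and
\[
R=X^{1/2},\quad B=X^{1/4},\quad \cL=\log X,\quad y=\exp(\sqrt{\cL}).
\]
We fix $0<\eta<1/100$, and then $0<\delta<\eta$ sufficiently small in terms of $\eta$. The numbers $A$ and $1/\ep$ are arbitrarily large. The letters $C$ and $c$ denote positive constants independent of $X$ and $A$. A function is \emph{divisor bounded} if it is $O(\tau^C\cL^C)$. For a smooth function $V$, we write $\|V\|$ for its $C^k$-norm, where $k$ is a sufficiently large absolute constant.

We treat two cases simultaneously.
\begin{itemize}
\item \emph{The cuspidal case}: $\lambda=\lambda_\pi$ with $\pi$ as in Theorem A, $F=1$ and $q_0=1$.
\item \emph{The abelian case}: $\lambda=1$, and $F$ is a function on $\cO/q_0\cO$, for a positive integer $q_0$, which is supported on the units and satisfies $\sum_{a,b\bmod q_0}F(a+ib^2)=0$.
\end{itemize}
In both cases $\lambda=e^{\ell}$, where $\ell$ is supported on prime powers and $|\ell(\fp^k)|\leq2/k$. Hence $|e^{\ell'}|\leq\tau$ whenever $|\ell'|\leq|\ell|$.

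Let $\square$ be the characteristic function of the positive squares, and let $\mathfrak H$ be the upper half plane. We fix $\Phi\in C_c^\infty(\mathfrak H)$ and put
\[
\ba(n)=\Phi(n/R)\,\square(\Im n),\qquad \langle f\rangle=\sum_{n\in\cO}f(n)\ba(n)F(n).
\]
A quantity is \emph{negligible} if it is $O(B^3\cL^{-A})$ for every $A$. Implied constants may depend on all the fixed data.

A \emph{polar box} is the set of $z\in\C^\times$ with $|z|$ and $\arg z$ in given intervals. A \emph{$Q$-cell} is the intersection of a polar box with a residue class of $\cO$ modulo a positive integer $q\leq Q$. Smooth weights are inserted in sums over cells by partial summation in polar coordinates.

\subsection{Exceptional elements}
An ideal is \emph{rough} if all prime factors of its norm exceed $y$, and \emph{smooth} if none does. We call $n\in\cO\smallsetminus\{0\}$ \emph{exceptional} if it has a smooth divisor of norm $>X^\delta$, or if $p^2$ divides $|n|^2$ for some prime $p>y$. Multiples of exceptional elements are exceptional. A rough element which is not exceptional is odd and primitive.

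\begin{lm}\label{L:exc}
Let $\mathcal A$ be the support of $\ba$, and fix $k\geq0$.
\begin{itemize}
\item[(1)] The number of pairs $(n,g)$, where $n\in\mathcal A$ and $g>G$ is a rational integer dividing $n$, is $O(B^3G^{-1/2})$.
\item[(2)] The sum of $\tau(n)^k$ over the exceptional $n\in\mathcal A$ is negligible.
\item[(3)] For $X^{1/4}\leq N\leq X$, the sum of $\tau(z)^k$ over the exceptional $z$ with $|z|^2\leq 4N$ is $O(N\cL^{-A})$.
\end{itemize}
\end{lm}
\begin{proof}
If $g\mid a+ib^2$, then $g\ll R$, and there are $O(R/g)$ choices of $a$ and $O(B/\sqrt g)$ choices of $b$. This shows (1).

Let $g(d)$ be the proportion of pairs $(a,b)$ modulo $d$ with $d\mid a^2+b^4$. It is multiplicative and $g(p)\leq2/p$. Sorting by the valuation of $b$ gives $g(p^j)\ll p^{-3j/4}$. For $d\leq B$, there are $O(g(d)B^3)$ elements of $\mathcal A$ with norm divisible by $d$. Every positive integer $m$ has a divisor $d\leq m^{1/5}$ with $\tau(m)\ll\tau(d)^C$ \cite[Lemma 2.2]{FI}. It follows that $\sum_{\mathcal A}\tau(n)^{2k}\ll B^3\cL^C$, so by Cauchy's inequality it suffices to prove (2) for $k=0$.

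If $n$ has a smooth divisor of norm $>X^\delta$, then $|n|^2$ has a divisor $d\in(X^\delta,X^\delta y]$ with no prime factor above $y$. By Rankin's trick with the exponent $1/\log y$, the sum of $g(d)$ over these $d$ is $O(e^{-\delta\sqrt\cL}\cL^C)$. If $p^2$ divides $|n|^2$ and $p>y$, then either $p\mid n$, which is covered by (1), or $\fp^2\mid n$ with $\Nm\fp=p$. The number of $n$ of the last kind is
\[
\ll\sum_{y<p\leq X^{1/3}}B(Rp^{-2}+1)+\sum_{p>X^{1/3}}Xp^{-2}\ll B^3/y.
\]
This shows (2). The same argument gives (3), since $O(N/\Nm\fd)$ of the elements $z$ are divisible by a given ideal $\fd$.
\end{proof}

\subsection{The spin}
For $z=r+is\equiv1\pmod 2$, let $\sigma(z)$ be the Jacobi symbol $(s/|r|)$. For other $z$, put $\sigma(z)=0$. Note that $\sigma(z)=0$ unless $z$ is primitive.

Given primitive $z_j=r_j+is_j$ $(j=1,2)$, we always write
\[
\Delta=\Im(\bar z_1z_2)=r_1s_2-r_2s_1,
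\]
and $|\Delta|=2^v\Delta'$ with $\Delta'$ odd if $\Delta\neq0$. For each $d\mid\Delta$ there is a unique $u\in(\Z/d)^\times$ with $z_2\equiv uz_1\pmod d$. The next lemma is a variant of \cite[Lemma 17.1]{FI}.

\begin{lm}\label{L:rec}
Let $z_1,z_2\equiv1\pmod2$ be primitive, with $r_1\equiv r_2\pmod 8$ and $\Delta\neq0$. Assume that $r_1>0$, and that $r_2>0$ or $\Delta>0$. Then $(u/\Delta')=\sigma(z_1)\sigma(z_2)$.
\end{lm}
\begin{proof}
Put $x_1=r_1\Delta$ and $x_2=-r_2\Delta$. We claim that the Hilbert symbol at an odd prime $p$ is
\[
(x_1,x_2)_p=\js{s_1}{p}^{{\rm ord}_pr_1}\js{s_2}{p}^{{\rm ord}_pr_2}\js up^{{\rm ord}_p\Delta}.
\]
If $p\nmid r_1r_2$, the symbol equals $(\Delta,r_1r_2)_p$, and $u\equiv r_2/r_1$ when $p\mid\Delta$. If $p$ divides only $r_1$, then $p\nmid\Delta$ and $x_2\equiv r_2^2s_1\pmod p$. If $p$ divides only $r_2$, then $p\nmid\Delta$ and $x_1\equiv r_1^2s_2\pmod p$. If $p$ divides both, then $s_1,s_2$ are units and $u\equiv s_2/s_1\pmod p$. In this case $x_1s_2+x_2s_1=\Delta^2$ gives $(x_1s_2,x_2s_1)_p=1$, so that $(x_1,x_2)_p=(x_1,s_1)_p(s_2,x_2)_p$. The claim follows in each case.

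Since $-x_2/x_1$ is a square in $\Q_2$, we have $(x_1,x_2)_2=1$. Since $x_1,x_2$ are not both negative, $(x_1,x_2)_\infty=1$. The product formula proves the lemma.
\end{proof}

Call $w$ \emph{primary} if $w\equiv1\pmod{2+2i}$. Every odd ideal has a unique primary generator. For primary primitive $w$, the Dirichlet symbol $(z/w)$ is the Jacobi symbol $(\Re(wz)/|w|^2)$. We quote \cite[Lemma 20.1 and Proposition 21.3]{FI}, where the spin appears as $[z]=i^{(r-1)/2}\sigma(z)$.

\begin{lm}\label{L:FI}\noindent
\begin{itemize}
\item[(1)] If $w$ is primary and primitive and $z\equiv1\pmod2$, then $\sigma(wz)=\pm\sigma(w)\sigma(z)(z/w)$. The sign depends only on $w$ and $z$ modulo $8$ and on the quadrants containing $w$, $z$ and $wz$.
\item[(2)] If $|\alpha_w|,|\beta_z|\leq1$ and $w$ runs over primary primitive elements, then
\[
\sum_{|w|^2\leq M_1}\sum_{|z|^2\leq M_2}\alpha_w\beta_z\js zw\ll(M_1+M_2)^{1/12}(M_1M_2)^{11/12+\ep}.
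\]
\end{itemize}
\end{lm}

\section{The estimation of linear forms}
In this section, all weight functions are smooth and supported in a fixed compact subset of $\mathfrak H$.

\subsection{The cuspidal case}
\begin{prop}\label{P:I}
Let $q\geq1$ and $w_0\in\cO$. For each $z$, let $V_z$ be a weight function with $\|V_z\|\leq1$. Then
\[
\sum_{0<|z|^2\leq X^{9/32}}\Bigl|\sum_{w\equiv w_0\,(q)}\lambda_\pi(w)V_z(zw/R)\,\square(\Im zw)\Bigr|\ll q^4B^{3-1/48+\ep}.
\]
\end{prop}

We begin with a form of the Voronoi formula. The adelic derivation is that of \cite{IT}, and the Kirillov model is used as in \cite{BH}. Fix a positive integer $L_0$ in the conductor of $\pi$, and put $L=q^2L_0$.

\begin{lm}\label{L:Vor}
Let $V$ be a weight function with $\|V\|\ll1$.
\begin{itemize}
\item[(1)] For all $x\in\C$ and $Y\in\C^\times$, we have $\sum_w\lambda_\pi(w)V(w/Y)e(\Im wx)\ll|Y|$.
\item[(2)] Let $\xi\in\cO$, and let $p_0$ be an integer prime to $L$. There are functions $\cW(w,t)$ of $w\in L^{-1}\cO$ and $t\in\C^\times$ with the following properties. Writing $\partial$ for the derivative in $\log|t|$, we have
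\begin{equation}\label{E:Pars}
\sum_w(1+|tw|)^{20}\bigl(|\cW(w,t)|^2+|\partial\cW(w,t)|^2\bigr)\ll1
\end{equation}
uniformly in $q,\xi,p_0,t$. For all primes $p\equiv p_0\pmod L$, all $\zeta\in\cO$ prime to $p$ and all $Y\in\C^\times$,
\[
\sum_w\lambda_\pi(w)V\Bigl(\frac wY\Bigr)e\Bigl(\frac{\Im\xi w}q+\frac{\Im\zeta w}p\Bigr)
=\epsilon\,|Y|\sum_{w}\cW\Bigl(w,\frac Y{p^2}\Bigr)e\Bigl(-\frac{\Im(w/\zeta)\bmod p}{p}\Bigr),
\]
where $|\epsilon|=1$ and $\epsilon$ is independent of $\zeta$.
\end{itemize}
\end{lm}
\begin{proof}
Put $\bn(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $\bd(t)=\left(\begin{smallmatrix}t&0\\0&1\end{smallmatrix}\right)$ and $\bw=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Let $\psi$ be the character of $\A_K/K$ with $\psi_\infty(x)=e(\Im x)$. It is unramified at all finite places. Let $\omega$ be the central character of $\pi$.

In the $\psi$-Whittaker model of $\pi$, take $W=\otimes W_v$, where $W_v$ is the normalized new vector for finite $v$, and $W_\infty$ is the smooth vector with $W_\infty(\bd(t))=|t|V(t)$. This vector exists because the Kirillov model contains $C_c^\infty(\C^\times)$ \cite{Ke}. It depends continuously on $V$ by the closed graph theorem. Hence the cusp form $\phi(g)=\sum_{\gamma\in K^\times}W(\bd(\gamma)g)$ and its archimedean derivatives of order at most $11$ are $O(1)$. For $x\in\A_K$, we have
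\begin{equation}\label{E:Four}
|Y|\,\phi\bigl(\bn(x)\bd(1/Y)_\infty\bigr)=\sum_{w\in\cO}\lambda_\pi(w)V(w/Y)\psi(wx).
\end{equation}
This shows (1).

Take $x_v=-\xi/q$ for $v\mid L$, $x_v=-\zeta/p$ for $v\mid p$, and $x_v=0$ otherwise. Then \eqref{E:Four} is the left hand side in (2). We multiply the argument of $\phi$ on the left by $\bw$, expand again, and write $\gamma=w/p^2$. The local factors are as follows.

For $v\mid p$, the identity $\bw\bn(x_v)=x_v\bn(-1/x_v)\bd(x_v^{-2})\left(\begin{smallmatrix}1&0\\1/x_v&1\end{smallmatrix}\right)$ gives
\[
W_v(\bd(\gamma)\bw\bn(x_v))=\omega_v(p)^{-1}\psi_v\bigl(w/(p\zeta)\bigr)W_v(\bd(w)).
\]
For $v\mid L$, the translate of $W_v$ by $\bw\bn(x_v)$ is fixed by the principal congruence subgroup of level $L$. So the factor is $W_v(\bd(wp_0^{-2})\bw\bn(x_v))$, and it vanishes unless $Lw$ is integral at $v$. At the other finite places the factor is $W_v(\bd(w))$. At infinity it is $\omega_\infty(Y)^{-1}W_\infty(\bd(wY/p^2)\bw)$.

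The formula in (2) therefore holds with $\cW(0,t)=0$ and
\[
\cW(w,t)=W(\bd(w)g_t),\qquad g_t=(\bd(t)\bw)_\infty\prod_{v\mid L}\bigl(\bd(p_0^{-2})\bw\bn(x_v)\bigr)_v.
\]
These are the Fourier coefficients of $x\mapsto\phi(\bn(x)g_t)$ on $\A_K/K$. Applying a suitable fixed element of the Lie algebra to $\phi$ multiplies them by $2\pi i\Re(tw)$ or by $2\pi i\Im(tw)$, or applies $\partial$ to them. Thus \eqref{E:Pars} follows from Parseval's identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:I}]
The trivial bound is $B^{3+\ep}$, so we may assume $L\leq B$. Fix $z$, write $V=V_z$ and $Y=R/z$, and let $g$ be the greatest common divisor of $\Re z$ and $\Im z$. We detect the congruence by additive characters. It then suffices to bound $S=\int_0^1G(\alpha)\theta(\alpha)d\alpha$, where
\[
G(\alpha)=\sum_w\lambda_\pi(w)V\Bigl(\frac wY\Bigr)e\Bigl(\frac{\Im\xi w}q+\alpha\Im zw\Bigr),\qquad
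\theta(\alpha)=\sum_bu\Bigl(\frac bB\Bigr)e(-\alpha b^2).
\]
Here $u\in C_c^\infty(0,\infty)$ is fixed, and $u(t)=1$ whenever $t^2$ is the imaginary part of a point in the support of $V$.

We use Jutila's variant of the circle method \cite{Ju}. Put $H=B^{1/12}$ and $Q=BH$. By the pigeonhole principle, there is a set of $\gg Q/(L\cL)$ primes in $(Q,2Q]$ which do not divide $|z|^2$ and lie in one class $p_0$ modulo $L$. Below, $p$ runs over this set. Put $\Lambda=\sum_p(p-1)\gg Q^2/(L\cL)$. Let $I$ be $R/(2\Lambda)$ times the sum of the characteristic functions of the arcs $|\alpha-s/p|\leq1/R$ modulo $1$, where $0<s<p$. The mean value of $I$ is $1$. Evaluating the Ramanujan sums, we see that its $m$-th Fourier coefficient is $O(Q\Lambda^{-1}\log(2|m|)\min(1,R/|m|))$ for $m\neq0$. Hence $\|1-I\|_2\ll LX^\ep/H$. By Lemma \ref{L:Vor}(1) and $\|\theta\|_2\ll B^{1/2}$, we obtain
\begin{equation}\label{E:Jut}
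S\ll\frac{LX^\ep B^{5/2}}{|z|H}+\sup_{|x|\leq1}|S_x|,\qquad
S_x=\frac1\Lambda\sum_p\sum_{0<s<p}(G\theta)\Bigl(\frac sp+\frac xR\Bigr).
\end{equation}
The shift $x/R$ only replaces $V(t)$ by $V(t)e(x\Im t)$ and $u(t)$ by $u(t)e(-xt^2)$. So we may take $x=0$.

By Poisson summation,
\[
\theta(s/p)=\frac{\epsilon_pB}{\sqrt p}\js{-s}p\sum_h\hat u(hB/p)\,e\bigl(\overline{4s}\,h^2/p\bigr),
\]
where $\epsilon_p$ is the sign of the quadratic Gauss sum and $\overline{4s}$ is the inverse of $4s$ modulo $p$. We apply Lemma \ref{L:Vor}(2) to $G(s/p)$ with $\zeta=sz$. The sum over $s$ becomes a Gauss sum, and we find that
\[
S_0=\frac{|Y|B}\Lambda\sum_{h,w}\sum_p\epsilon'_p\js{n(h,w)}p\kappa(h,w;p).
\]
Here $|\epsilon'_p|=1$, and
\[
n(h,w)=L|z|^2h^2-4\Im(Lw\bar z)\in\Z,\qquad\kappa(h,w;P)=\hat u(hB/P)\,\cW(w,Y/P^2).
\]
Put $T_P(n)=\sum_{p\leq P}\epsilon_p'(n/p)$ and $\kappa^*=|\kappa|+Q|\partial\kappa/\partial P|$. By partial summation,
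\[
S_0\ll\frac{|Y|B}\Lambda\sup_{Q\leq P\leq2Q}\sum_{h,w}\kappa^*(h,w;P)\,|T_P(n(h,w))|.
\]

Consider the range where $1+|h|/H+|w|/(H^2|z|)$ lies between $J$ and $2J$, with $J$ a power of $2$. In this range $\sum(\kappa^*)^2\ll HJ^{-20}$ by \eqref{E:Pars}, and $n(h,w)\ll N_1=J^2L|z|^2H^2$. When $h$ and $n$ are given, the points $Lw$ lie on a line and are spaced by $|z|/g$. So each value of $n$ occurs $O(J^2LH^3g)$ times.

Heath-Brown's quadratic large sieve \cite[Theorem 1]{HB} states that the matrix $(n/m)$, indexed by odd square-free $m\leq M$ and $n\leq N$, has squared norm $O((MN)^\ep(M+N))$. Writing $n=\pm2^jk^2n_0$ with $n_0$ odd and square-free, and using $|z|\leq B$, we deduce
\[
\sum_{|n|\ll N_1}|T_P(n)|^2\ll(N_1Q)^\ep Q\bigl(N_1+QN_1^{1/2}\bigr)\ll X^\ep J^3LB^2H^3|z|.
\]
By Cauchy's inequality and summation over $J$, it follows that
\[
S_0\ll X^\ep L^2g^{1/2}B^2H^{3/2}|z|^{-1/2}.
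\]
We insert this in \eqref{E:Jut} and sum over $|z|^2\leq D=B^{9/8}=X^{9/32}$. The result is
\[
\ll X^\ep L^2\bigl(B^{5/2}H^{-1}D^{1/2}+B^2H^{3/2}D^{3/4}\bigr)=X^\ep L^2\bigl(B^{3-1/48}+B^{3-1/32}\bigr).\qedhere
\]
\end{proof}

\subsection{The untwisted case}
For primitive $w$, choose $z_w\in\cO$ with $z_ww=\nu_w+i$ and $\nu_w\in\Z$. Then $z_w,\bar w$ is a $\Z$-basis of $\cO$. The solutions of $\Im zw=b^2$ are
\begin{equation}\label{E:param}
z=b^2z_w+t\bar w\quad(t\in\Z),\qquad\text{and then}\quad zw=(b^2\nu_w+t|w|^2)+ib^2.
\end{equation}
The following estimate is proved by the method of Fouvry and Iwaniec \cite{FoI}. It will be used in both cases of \S\ref{SS:notation}.

\begin{prop}\label{P:level}
Let $1\leq q,M\leq X$. For each primitive $w$, let $V_w$ be a weight function with $\|V_w\|\leq1$, and let $h_w$ be a function on $(\Z/q)^2$ bounded by $1$, with mean value $\mu_w$. With $z$ as in \eqref{E:param}, put
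\[
E_w=\sum_{b>0}\sum_{t}h_w(b,t)V_w(zw/R)-\mu_w\frac{B^3}{|w|^2}\int_0^\infty\!\!\int_{-\infty}^\infty V_w(x+is^2)\,dx\,ds.
\]
Then $\sum_{|w|^2\leq M}|E_w|\ll q^CX^\ep(M^{1/2}B^{3/2}+B^2)$, with $C$ absolute.
\end{prop}
\begin{proof}
Expanding in Fourier series, we may assume that $V_w(x+is^2)=f_1(x)f_2(s)$ is independent of $w$. We may also assume that $h_w$ is the characteristic function of a class $(b_0,t_0)$, and that $m=|w|^2$ lies in $(M/2,M]$. By Poisson summation, the sum over $t$ is
\[
\frac R{qm}f_2\Bigl(\frac bB\Bigr)\sum_k\hat f_1\Bigl(\frac{kR}{qm}\Bigr)e\Bigl(\frac{kb^2\nu_w}{qm}+\frac{kt_0}q\Bigr).
\]
After summation over $b$, the term $k=0$ gives the main term with an error $O(R/m)$.

For $k\neq0$, fix the sign of $k$ and its class modulo $q$. Then $kb^2=qn+j$ with $j$ fixed, and the exponential is $e(n\nu_w/m)$ times a factor depending only on $w$. We have $\nu_w^2+1\equiv0\pmod m$, and the pair $(m,\nu_w\bmod m)$ determines $w$ up to units. By \cite[Lemma 3.2]{FI},
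\[
\sum_{M/2<m\leq M}\ \sum_{\nu^2+1\equiv0\,(m)}\Bigl|\sum_{|n|\leq N}\alpha_ne(n\nu/m)\Bigr|^2\ll(M+N)\sum_n|\alpha_n|^2.
\]
Omit the weight $\hat f_1$ for the moment, and restrict to $0<|k|\leq T$. Each $n$ occurs $O((TX)^\ep)$ times. So by Cauchy's inequality these terms contribute
\[
\ll\frac R{qM}M^{1/2}(M+TR)^{1/2}(TB)^{1/2}(TX)^\ep.
\]
With $T_0=qM/R$, this is $O((1+T/T_0)^2M^{1/2}B^{3/2}X^\ep)$. The derivative of $\hat f_1(kR/qm)$ in $k$ is $O(T_0^{-1}(1+|k|/T_0)^{-4})$, uniformly in $m$. Partial summation in $k$ finishes the proof.
\end{proof}

\section{Sums of spins}
Here we show that $\lambda$ does not correlate with the spin.

\begin{prop}\label{P:spin}
There are absolute constants $C,c>0$ such that, for every $M\geq2$ and every $Q$-cell $\cC$ in the disc $|w|^2\leq M$,
\[
\sum_{w\in\cC}\lambda(w)\sigma(w)\ll Q^CM^{1-c}.
\]
\end{prop}
\begin{proof}
We subdivide the cell, and replace $w$ by $-w$ if necessary. We may then assume that $\cC$ lies in the region $M/2<|w|^2\leq M$, $\Re w>0$, and that its class is $w_0\bmod q$ with $8\mid q$ and $w_0\equiv1\pmod2$. We may also assume that $q$ is at most a small power of $M$.

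First let $\lambda=1$. For fixed $r=\Re w$, the number $s=\Im w$ runs over $O(1)$ intervals in a class modulo $q$. We detect the class by Dirichlet characters. By the P\'olya--Vinogradov inequality, the sum over $s$ is $O((qr)^{1/2}\log qr)$, unless $r$ is a square times a divisor of $q$. The total is $O(qM^{3/4}\log M)$.

Now let $\lambda=\lambda_\pi$. In this proof we define $X$ by $M=X^{73/100}$, and we take $\Phi\geq0$ non-zero. Let $Z$ be a small power of $M$. At the cost of an error $O(M^{1+\ep}/Z)$, we replace the polar box by a weight $\phi(w/\sqrt M)$ supported in it, where $0\leq\phi\leq1$ and $\|\phi\|\ll Z^C$.

For primitive $w\equiv w_0\pmod q$, let $r(w)$ be the sum of $\ba(zw)$ over the primitive $z\equiv\bar w\pmod8$. In terms of \eqref{E:param}, the conditions on $z$ are $4\mid b$, $t\equiv1\pmod8$ and $(b,t)=1$. We remove the last one by M\"obius inversion over $g\mid(b,t)$. We use Proposition \ref{P:level} for $g\leq Z^2$, and Lemma \ref{L:exc}(1) for $g>Z^2$. This gives a constant $\kappa>0$, depending only on $\Phi$, such that
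\begin{equation}\label{E:r}
\sum_{M/2<|w|^2\leq M}\Bigl|\frac{|w|^2r(w)}{B^3}-\kappa\Bigr|\ll M^{1+\ep}\bigl(Z^{-1}+Z^CX^{-1/100}\bigr).
\end{equation}

If $z$ contributes to $r(w)$ and $\Re w>0$, then Lemma \ref{L:rec} applies to $(z_1,z_2)=(\bar w,z)$, with $\Delta=b^2$. As $\Delta'$ is a square, we have $\sigma(z)=\sigma(\bar w)=\pm\sigma(w)$, and the sign depends only on $w_0$. Therefore
\begin{multline*}
\sum_{w}\lambda(w)\sigma(w)\phi\Bigl(\frac w{\sqrt M}\Bigr)\frac{|w|^2r(w)}{B^3}\\
=\pm\frac M{B^3}\sum_{z\equiv\bar w_0\,(8)}\sigma(z)\sum_w\lambda(w)\phi\Bigl(\frac w{\sqrt M}\Bigr)\frac{|w|^2}M\ba(zw),
\end{multline*}
where $w$ runs over the primitive elements congruent to $w_0$. On the right hand side, $|z|^2\asymp X^{27/100}$ and $27/100<9/32$. We remove the primitivity of $w$ by M\"obius inversion over the rational integers $g\mid w$. We use Proposition \ref{P:I} for $g\leq Z^2$, and Lemma \ref{L:exc}(1) for $g>Z^2$. The right hand side is then
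\[
\ll M^{1+\ep}\bigl(Z^{-1}+(qZ)^CB^{-1/48}\bigr).
\]
Together with \eqref{E:r}, this proves the proposition.
\end{proof}

\begin{cor}\label{C:spin}
Let $\cC$ be a $Q$-cell in the disc $|z|^2\leq N$, and let $\alpha,\gamma$ be arithmetic functions bounded by $1$.
\begin{itemize}
\item[(1)] If $\gamma$ is supported on norms $\leq D$, then $\sum_{\cC}(\gamma*\lambda)\sigma\ll(QD)^CN^{1-c}$.
\item[(2)] If $\alpha$ and $\gamma$ are supported on norms $\geq D$, then $\sum_\cC(\alpha*\gamma)\sigma\ll Q^4N^{1+\ep}D^{-1/60}$.
\end{itemize}
\end{cor}
\begin{proof}
Write $z=dw$ with $d$ primary. Only primitive $d$ and $w\equiv1\pmod2$ contribute. By Lemma \ref{L:FI}(1), on each of $O(1)$ sectors $\sigma(dw)$ is $\sigma(w)$ times a function of $w$ modulo $8|d|^2$. So (1) follows from Proposition \ref{P:spin}.

For (2), restrict $|d|$ and $|w|$ to dyadic ranges. Split each range into classes modulo $8q$, where $q$ is the modulus of $\cC$, and into $O(Z^2)$ polar boxes of relative width $1/Z$, where $Z=D^{1/60}$. The pairs of boxes whose product meets an axis or the boundary of the box of $\cC$ contain $O(N/Z)$ pairs $(d,w)$. Each of the other $O(Q^4Z^4)$ pieces contributes $O(N^{1+\ep}D^{-1/12})$, by Lemma \ref{L:FI}.
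\end{proof}

\section{The estimation of bilinear forms (I)}
In this section and the next, $X^{1/4+\eta}\leq N\leq X^{1/2-\eta}$. Fix a class modulo $8$ which is $1$ modulo $2$. Let $\cZ$ be the set of primitive $z$ in this class with $\Re z>0$ and $N/2\leq|z|^2\leq4N$. For $z_1,z_2\in\cZ$, we have $|\Delta|\leq4N$, and $\Delta=0$ only if $z_1=z_2$. Moreover,
\begin{equation}\label{E:few}
\text{given $z_1$ and $\Delta$, there are $O(1)$ choices of $z_2$,}
\end{equation}
because $z_2$ is determined modulo $\Z z_1$.

For odd $d\geq1$, define a matrix on $\cZ\times\cZ$ by
\[
K_d(z_1,z_2)=\one(d\mid\Delta)\js ud.
\]
Let $\cK(D)$ be the operator norm of $\sum_{D\leq d<2D}K_d$, the sum being over odd $d$. Our goal here is the following analogue of \cite[Proposition 14.1]{FI}. The devices of flipping and enlarging the moduli are due to Friedlander and Iwaniec.

\begin{prop}\label{P:K}
For $1\leq D\leq N$, we have $\cK(D)\ll ND^{-1/3}+N^{1+\ep}(D/N)^{1/18}$.
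\end{prop}

A \emph{line} modulo $d$ is a set $l=(\Z/d)^\times z_l$ with $z_l$ primitive. Define $f_l$ on $\cO/d$ by $f_l(tz_l)=(t/d)$, and by $f_l=0$ outside $l$. For $\gamma\in\C^\cZ$, we have
\begin{equation}\label{E:pos}
\gamma^*K_d\gamma=\sum_l\Bigl|\sum_z\gamma(z)f_l(z)\Bigr|^2.
\end{equation}
Thus $K_d$ is positive semi-definite. In particular, $\sum_{D\leq d<2D}c_dK_d$ has norm $O(\cK(D))$ if $|c_d|\leq1$. Note also that $m\mid\Delta$ is an equivalence relation on $\cZ$. Hence entrywise multiplication by $\one(m\mid\Delta)$ does not increase the norm of a matrix.

\subsection{Small moduli}
\begin{lm}\label{L:small}
We have $\cK(D)\ll D^\ep(ND^{-1/2}+DN^{1/2}+D^2)$.
\end{lm}
\begin{proof}
Identify $\cO$ with $\Z^2$. Let $S(q)$ be the sum of $|\sum_z\gamma(z)e(\xi\cdot z)|^2$ over the $\xi\in(\Q/\Z)^2$ of order $q$. Write $d=d_0m^2$ with $d_0$ square-free. The functions $f_l$ are orthogonal and have squared norm $\varphi(d)$. The Fourier transform $\sum_t(t/d)e(t\xi\cdot z_l)$ of $f_l$ vanishes unless $d_0$ divides the order of $\xi$. So Bessel's inequality gives
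\[
\gamma^*K_d\gamma\leq d^{-1}\sum_{d_0\mid q\mid d}S(q).
\]
Given $q$ and $d_0\mid q$, the integer $d/q$ lies in a fixed class modulo squares. Hence
\begin{equation}\label{E:Sq}
\sum_{D\leq d<2D}\gamma^*K_d\gamma\ll D^{-1/2+\ep}\sum_{q<2D}q^{-1/2}S(q).
\end{equation}
The points $\xi$ of order $q\leq Q$ in a disc of radius $N^{-1/2}$ give primitive vectors $(q,q\xi)\in\Z^3$. These lie in a cylinder centred at the origin, of length $O(Q)$ and radius $O(QN^{-1/2})$. According as they span a line, a plane or the whole space, their number is $O(1)$, $O(Q^2N^{-1/2})$ or $O(Q^3N^{-1})$. By the large sieve inequality in two dimensions,
\[
\sum_{q\leq Q}S(q)\ll(N+Q^2N^{1/2}+Q^3)\|\gamma\|_2^2.
\]
We insert this in \eqref{E:Sq}, and the lemma follows.
\end{proof}

\subsection{Large moduli}
\begin{lm}\label{L:flip}
For $N^{1/2}\leq D\ll N$, we have $\cK(D)\ll N^\ep(N^{2/3}D^{1/3}+N^{3/2}D^{-1})$.
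\end{lm}
\begin{proof}
Take $\phi\in C_c^\infty(0,\infty)$ with $\phi\geq0$, and $\phi=1$ on $[1,2]$. By positivity it suffices to bound the norm of $\sum_d\phi(d/D)K_d$. The diagonal entries are $O(D)$, which is acceptable. Off the diagonal, we put $e=\Delta'/d$. By Lemma \ref{L:rec}, the entry is
\[
\sigma(z_1)\sigma(z_2)\sum_{j}\sum_{e\text{ odd}}\one(2^j\,\|\,\Delta)\,\phi\Bigl(\frac{|\Delta|}{2^jeD}\Bigr)K_e(z_1,z_2),
\]
and this expression vanishes on the diagonal. Consider the part with $j$ fixed and $E\leq e<2E$. There are $O(\cL^2)$ non-zero parts, and for these $\vartheta=2^jED/N\ll1$. We bound the norm of such a part in two ways.

Its entries are $O(N^\ep)$. By \eqref{E:few}, each row and each column has $O(ED)$ non-zero entries. So its norm is $O(N^\ep ED)$.

Next we show that its norm is $O(\cK(E))$. We have $|\Delta|=|z_1z_2\sin\theta|$, where $\theta=\arg z_2-\arg z_1$. For a suitable fixed $\phi_1\in C_c^\infty(0,\infty)$, Mellin inversion gives
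\[
\phi\Bigl(\frac{|\Delta|}{2^jeD}\Bigr)=\int\tilde\phi(t)\Bigl(\frac{|z_1||z_2|}{2^jeD}\Bigr)^{it}\cdot\phi_1\Bigl(\frac{|\sin\theta|}\vartheta\Bigr)|\sin\theta|^{it}\,dt,
\]
with $\tilde\phi$ rapidly decreasing. The $k$-th Fourier coefficient of the function of $\theta$ appearing here is $O((1+|t|)^2\min(\vartheta,\vartheta^{-1}k^{-2}))$. The sum of these bounds over $k$ is $O((1+|t|)^2)$, uniformly in $\vartheta$. For fixed $t$ and $k$, we are left with $\sum_ee^{-it}K_e$, multiplied on both sides by unitary diagonal matrices, and entrywise by $\one(2^j\mid\Delta)-\one(2^{j+1}\mid\Delta)$. This proves the second bound.

Since $E\ll N/D\leq N^{1/2}$, Lemma \ref{L:small} shows that the norm of the part is
\[
\ll N^\ep\bigl(\min(ED,NE^{-1/2})+EN^{1/2}\bigr)\ll N^\ep\bigl(N^{2/3}D^{1/3}+N^{3/2}D^{-1}\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:K}]
For $D\leq N^{7/16}$ we use Lemma \ref{L:small}. Otherwise, put $Y=N/D\leq N^{9/16}$ and $P=Y^{1/6}$. For odd $m$, a line modulo $d$ is a union of $O(m^{2+\ep})$ lines modulo $dm^2$, and $(t/dm^2)=(t/d)$ for units $t$. By \eqref{E:pos} and Cauchy's inequality, $\gamma^*K_d\gamma\ll m^{2+\ep}\gamma^*K_{dm^2}\gamma$. We average over the odd $m\in[P,3P]$ and apply Lemma \ref{L:flip} to moduli of size $DP^2\in[N^{1/2},N]$. This gives
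\[
\cK(D)\ll N^\ep P\Bigl(N^{2/3}(DP^2)^{1/3}+\frac{N^{3/2}}{DP^2}\Bigr)=N^\ep\bigl(NY^{-1/18}+N^{1/2}Y^{5/6}\bigr).
\]
The first term dominates because $Y\leq N^{9/16}$.
\end{proof}

\section{The estimation of bilinear forms (II)}
\begin{defn}
Let $\beta$ be a divisor bounded arithmetic function. Assume that it is supported on elements which are rough or exceptional and satisfy $N/2\leq|z|^2\leq4N$. We call $\beta$ \emph{uniform} if the following hold.
\begin{itemize}
\item[(U1)] For every $A$ and every $\cL^A$-cell $\cC$, we have $\sum_\cC\beta\ll N\cL^{-A}$.
\item[(U2)] For some fixed $c>0$ and every $N^c$-cell $\cC$, we have $\sum_\cC\beta\sigma\ll N^{1-c}$.
\end{itemize}
\end{defn}

\begin{prop}\label{P:II}
If $\alpha$ is divisor bounded and $\beta$ is uniform, then $\langle\alpha*\beta\rangle$ is negligible.
\end{prop}

The proof occupies the rest of this section. We have
\[
\langle\alpha*\beta\rangle=\frac14\sum_{w,z}\alpha(w)\beta(z)\ba(zw)F(zw).
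\]
The even or imprimitive $z$ in the support of $\beta$ are exceptional. By Lemma \ref{L:exc}, we may delete them without affecting the conclusion, (U1) or (U2). Multiplying $z$ by a unit and $w$ by its inverse, we may assume that $\Re z$ is odd and positive. We then fix $z$ and $w$ modulo $8q_0$, so that $F(zw)$ is constant. Now $\beta$ is a function on $\cZ$ satisfying (U1) and (U2). Since $|w|^2\asymp X/N$, by Cauchy's inequality it suffices to prove
\begin{equation}\label{E:goal}
\sum_{z_1,z_2\in\cZ}\beta(z_1)\overline{\beta(z_2)}\,T(z_1,z_2)\ll B^2N\cL^{-A},
\end{equation}
where $T(z_1,z_2)=\sum_w\ba(z_1w)\overline{\ba(z_2w)}$. The diagonal contributes $O(B^{3+\ep})$, which is acceptable.

\subsection{Poisson summation}
Let $z_1\neq z_2$. The map $w\mapsto(\Im z_1w,\Im z_2w)$ is a bijection from $\cO$ onto the lattice of $(m_1,m_2)$ with $m_2\equiv um_1\pmod\Delta$. For $t_1,t_2>0$, let $\omega\in\C$ be the solution of $\Im z_j\omega=t_j^2$ $(j=1,2)$, and put $f(t_1,t_2)=\Phi(z_1\omega)\overline{\Phi(z_2\omega)}$. We extend $f$ by zero. Then $T(z_1,z_2)$ is the sum of $f(b_1/B,b_2/B)$ over the solutions of $b_2^2\equiv ub_1^2\pmod\Delta$. Hence
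\[
T(z_1,z_2)=\frac{B^2}{\Delta^2}\sum_{h\in\Z^2}G(h)\hat f\Bigl(\frac{Bh}{|\Delta|}\Bigr),\qquad
G(h)=\sum_{\substack{b_1,b_2\bmod\Delta\\b_2^2\equiv ub_1^2}}e\Bigl(\frac{h_1b_1+h_2b_2}{|\Delta|}\Bigr).
\]
The derivatives of $f$ of order $k$ are $O((N/|\Delta|)^k)$. We have $4t_1t_2\,dt_1dt_2=|\Delta|\,d\omega$, and $|\omega|\asymp N^{-1/2}$ on the support of $f$. Therefore
\begin{equation}\label{E:fhat}
\hat f\Bigl(\frac{Bh}{|\Delta|}\Bigr)\ll_k\frac{|\Delta|}N\Bigl(1+\frac{B|h|}N\Bigr)^{-k},\qquad
\hat f(0)=|\Delta|\int_\C\Psi(z_1\omega)\overline{\Psi(z_2\omega)}\,d\omega,
\end{equation}
where $\Psi(\zeta)=\Phi(\zeta)/(2\sqrt{\Im\zeta})$.

The sum $G(h)$ is the product of a sum modulo $\Delta'$ and a sum modulo $2^v$. In each of them we detect the congruence by additive characters, which produces a product of two quadratic Gauss sums. Evaluating these, we find that the odd factor is
\[
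\sum_{kd=\Delta',\ k\mid h}k\js ud c_d\Bigl(\frac{h_1^2-uh_2^2}{k^2}\Bigr),
\]
where $c_d$ is the Ramanujan sum. The even factor is at most $2\sum_{t\bmod2^v}(t,2^v)\leq2(v+1)2^v$ in absolute value. For $h=0$ it equals $v2^v$, because $u\equiv1\pmod 8$ is a square modulo $2^v$. Thus
\begin{equation}\label{E:G}
G(h)\ll X^\ep2^v(\Delta',h_1^2-uh_2^2),\qquad
\frac{G(0)}{|\Delta|}=v\sum_{d\mid\Delta'}\frac{\varphi(d)}d\js ud.
\end{equation}

\subsection{The non-zero frequencies}
By \eqref{E:fhat}, we may restrict to $|h|\leq H=X^\ep N/B$. By \eqref{E:G}, the terms with $h\neq0$ contribute to \eqref{E:goal} at most
\begin{equation}\label{E:nz}
X^\ep\frac{B^2}N\sum_{z_1\neq z_2}\ \sum_{0<|h|\leq H}\frac{(\Delta',h_1^2-uh_2^2)}{\Delta'}.
\end{equation}
All coordinates of $z_1,z_2$ are non-zero. We treat the pairs with $r_1\geq|s_1|$; for the others, exchange the roles of $r$ and $s$. The greatest common divisor in \eqref{E:nz} divides $E=r_1h_1^2-r_2h_2^2$.

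Fix $r_1,r_2,h$ with $E\neq0$, and put $g=(r_1,r_2)$. Then $\Delta=gj$, and each $j$ arises from $O(g)$ pairs $(s_1,s_2)$, because $s_1$ is determined modulo $r_1/g$. The summand is at most $(j',E)/j'$, where $j'$ is the odd part of $|j|$, and the sum of this over $0<|j|\leq4N$ is $O(X^\ep)$. Summing over $r_1,r_2,h$, we obtain $O(X^\ep NH^2)$.

If $E=0$, then $h_1h_2\neq0$, and by the divisor bound there are $O(X^\ep N^{1/2}H)$ choices of $r_1,r_2,h$. These terms give $O(X^\ep N^{3/2}H)$. Hence \eqref{E:nz} is
\[
\ll X^\ep(N^2+BN^{3/2})\ll B^2NX^{-\eta/2+\ep}.
\]

\subsection{The zero frequency}
Fix $\omega$ with $|\omega|\asymp N^{-1/2}$. The function $\gamma(z)=\beta(z)\Psi(z\omega)$ again satisfies (U1) and (U2), and $\|\gamma\|_2^2\ll N\cL^C$. In view of \eqref{E:fhat} and \eqref{E:G}, it remains to prove
\begin{equation}\label{E:zero}
\sum_{z_1\neq z_2}\gamma(z_1)\overline{\gamma(z_2)}\;v\sum_{d\text{ odd}}\frac{\varphi(d)}dK_d(z_1,z_2)\ll N^2\cL^{-A}.
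\end{equation}
Let $\kappa>0$ be small in terms of the constant in (U2), and put $D_1=N^{1-\kappa}$. Let $\phi$ be smooth, with $0\leq\phi\leq1$, $\phi=0$ on $[0,1]$ and $\phi=1$ on $[2,\infty)$. We split \eqref{E:zero} by the weights $1-\phi(d/D_1)$ and $\phi(d/D_1)$.

In the first part we write $v=\sum_{2\leq2^j\leq4N}\one(2^j\mid\Delta)$, and distinguish three ranges.
\begin{itemize}
\item $d\geq\cL^A$. We restore the diagonal at a cost of $O(D_1N\cL^C)$. By Proposition \ref{P:K} and the remarks after \eqref{E:pos}, these terms give $O(N^2\cL^{C-A/3})$.
\item $d<\cL^A$ and $2^j>\cL^A$. By \eqref{E:few}, each row has $O(N/(2^jd))$ non-zero entries off the diagonal. These terms give $O(N^2\cL^{C-A})$.
\item $d<\cL^A$ and $2^j\leq\cL^A$. For fixed $z_2$, the kernel is periodic in $z_1$ modulo $2^jd$. By (U1), used with a larger exponent, these terms give $O(N^2\cL^{-A})$.
\end{itemize}
As $A$ is arbitrary, the first part is acceptable.

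In the second part we put $e=\Delta'/d$ and write $\varphi(d)/d=\sum_{k\mid d}\mu(k)/k$. By Lemma \ref{L:rec}, this part equals
\[
\sum_{j}\sum_{e,k\text{ odd}}\frac{j\mu(k)}k\sum_{z_1,z_2}(\gamma\sigma)(z_1)\overline{(\gamma\sigma)(z_2)}\;\one(2^j\,\|\,\Delta,\ ek\mid\Delta)\,K_e(z_1,z_2)\,\phi\Bigl(\frac{|\Delta|}{2^jeD_1}\Bigr),
\]
and $2^je\leq4N^\kappa$ in the non-zero terms. By \eqref{E:few}, the terms with $k>N^\kappa$ give $O(N^{2-\kappa+\ep})$. In the remaining terms, fix $j,e,k$ and $z_2$. Then $(\gamma\sigma)(z_1)$ is multiplied by a function of period $O(N^{2\kappa})$, and by a smooth function of $z_1/\sqrt N$ whose first two derivatives are $O(N^{2\kappa})$. By (U2), these terms give $O(N^{2-c+O(\kappa)})$. This proves \eqref{E:zero}, and with it Proposition \ref{P:II}.\qed

\section{Sums over primes}
We now combine the preceding estimates to prove the following theorem.

\begin{thm}\label{T:main}
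In both cases of \S\ref{SS:notation}, we have
\[
\sum_{(a,b)\in\cP(X)}\lambda(a+ib^2)F(a+ib^2)=o(X^{3/4}/\log X).
\]
\end{thm}

\subsection{A sieve identity}
The next lemma is a continuous form of the argument in Harman's sieve \cite{Ha}, in which prime factors are collected until their product first exceeds a bound.

\begin{lm}\label{L:id}
Let $U\geq1$, and let $f$ be an arithmetic function with $f(\cO)=0$. Then
\[
e^{-f}=[e^{-f}]_{\leq U}-\int_0^1\bigl[f*[e^{-tf}]_{\leq U}\bigr]_{>U}*e^{-(1-t)f}\,dt.
\]
\end{lm}
\begin{proof}
Since $[f*e^{-tf}]_{\leq U}=[f*[e^{-tf}]_{\leq U}]_{\leq U}$, the integrand is the derivative in $t$ of $[e^{-tf}]_{\leq U}*e^{-(1-t)f}$.
\end{proof}

Put $U=X^{1/4+\eta}$, and write $\ell=\ell_0+\ell_1+\ell_2+\ell_3$ as follows. The function $\ell_0$ is the restriction of $\ell$ to the smooth prime powers. The functions $\ell_1$ and $\ell_2$ are its restrictions to the rough prime powers with norm in $(y,X^{1/4-2\eta}]$ and in $(U,X^{1/2-\eta}]$ respectively, and $\ell_3$ is the rest. Put
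\[
\lambda_{\rm r}=\lambda*e^{-\ell_0},\qquad\lambda_0=\lambda*[e^{-\ell_0}]_{\leq X^\delta},\qquad\beta_t=\bigl[\ell_1*[e^{-t\ell_1}]_{\leq U}\bigr]_{>U}.
\]
Then $\lambda_{\rm r}$ is the restriction of $\lambda$ to the rough ideals, and $\lambda_0=\lambda_{\rm r}$ at the elements which are not exceptional. Both $\beta_t$ and $\ell_2$ are supported on rough ideals with norm in $(X^{1/4+\eta},X^{1/2-\eta}]$. We apply Lemma \ref{L:id} to $e^{\ell_2+\ell_3}=\lambda_{\rm r}*e^{-\ell_1}$, and differentiate $e^{t\ell_2+\ell_3}$ in $t$. This gives
\begin{equation}\label{E:dec}
e^{\ell_3}=\lambda_{\rm r}*[e^{-\ell_1}]_{\leq U}-\int_0^1\bigl(\beta_t*e^{t\ell_1+\ell_2+\ell_3}+\ell_2*e^{t\ell_2+\ell_3}\bigr)dt.
\end{equation}

\subsection{The linear term}
\begin{lm}\label{L:lin}
Let $\alpha$ be divisor bounded and supported on rough ideals.
\begin{itemize}
\item[(1)] In the abelian case, suppose that $\alpha$ is supported on norms $O(X^{3/4-\eta})$. Let $\rho$ be a smooth function of the norm with $x^k\rho^{(k)}(x)\ll_kX^\ep$ for all $k\geq0$. Then $\langle\alpha*(\rho\lambda_0)\rangle$ is negligible.
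\item[(2)] In both cases, if $\alpha$ is supported on norms $\leq U$, then $\langle\alpha*\lambda_{\rm r}\rangle$ is negligible.
\end{itemize}
\end{lm}
\begin{proof}
In (1), let $w$ be the variable of $\alpha$. By Lemma \ref{L:exc}(2), we may assume that $w$ is primitive. Here $\lambda_0(z)$ is the sum of $\mu(\fd)$ over the smooth $\fd\mid z$ with $\Nm\fd\leq X^\delta$. For each $\fd$, we apply Proposition \ref{P:level} with
\[
q=q_0\Nm\fd,\qquad h_w=\one(\fd\mid z)F(zw),\qquad V_w(\zeta)=\Phi(\zeta)\rho(X|\zeta/w|^2).
\]
If $\fd w$ is not prime to $q_0$, then $h_w=0$. Otherwise, by \eqref{E:param} and the Chinese remainder theorem, $\mu_w$ is a multiple of $\sum_{a,b}F(a+ib^2)=0$. So there is no main term, and the sum is $O(B^3X^{C\delta-\eta/2+\ep})$. This shows (1), as $\delta$ is small.

In (2), we may replace $\lambda_{\rm r}$ by $\lambda_0$, by Lemma \ref{L:exc}(2). The abelian case then follows from (1). The cuspidal case follows from Proposition \ref{P:I}, since $UX^\delta\leq X^{9/32}$.
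\end{proof}

\subsection{The bilinear terms}
Let $\beta$ be the restriction of $\beta_t$ or $\ell_2$ to $N<|z|^2\leq2N$, where $U\leq N\leq X^{1/2-\eta}$. All estimates below are uniform for $0\leq t\leq1$.

\begin{lm}\label{L:U2}
The function $\beta$ satisfies {\rm (U2)}.
\end{lm}
\begin{proof}
Consider first $\ell_2$. The smooth prime powers contribute $O(N^{1/2+\ep})$. So by partial summation we may replace $\ell_2$ by $\Lambda=\ell\log\Nm$. Put $m=e^{-\ell}$, and let $D$ be a small power of $N$. Vaughan's identity reads
\[
[\Lambda]_{>D}=[m]_{\leq D}*(\lambda\log\Nm)-[m]_{\leq D}*[\Lambda]_{\leq D}*\lambda+[m]_{>D}*([\Lambda]_{>D}*\lambda).
\]
After removing the logarithm by partial summation, we apply Corollary \ref{C:spin}(1) to the first two terms. We apply Corollary \ref{C:spin}(2) to the last one.

Now consider $\beta_t$. Let $\fq$ be the variable of $\ell_1$, and let $\kappa>0$ be small in terms of $\eta$. Since $\Nm\fq\leq X^{1/4-2\eta}$, the norm of $z/\fq$ exceeds $X^{3\eta}$. So Corollary \ref{C:spin}(2) covers the terms with $\Nm\fq>X^\kappa$.

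For fixed $\fq$ with $\Nm\fq\leq X^\kappa$, we have to sum $e^{-t\ell_1}(z/\fq)\sigma(z)$ over the part of the cell where $|z|^2\leq U\Nm\fq$. We apply Lemma \ref{L:id} with $f=t\ell_1$ and with $X^\eta$ in place of $U$. The first term does not contribute. In the integral, $z$ is the product of a factor with norm in $(X^\eta,X^{1/4-\eta}]$ and a cofactor of norm at least $X^{2\eta}$. Hence Corollary \ref{C:spin}(2) saves $X^{\eta/60-\ep}$, which outweighs the $O(X^\kappa)$ choices of $\fq$.
\end{proof}

\begin{lm}\label{L:bil}
If $\alpha$ is divisor bounded and supported on rough ideals, then $\langle\alpha*\beta\rangle$ is negligible.
\end{lm}
\begin{proof}
We first recall the prime number theorem in cells. For a cell $\cC$ with modulus $q$, let $\int_\cC$ denote the integral over its polar box divided by $\#(\cO/q)^\times$ if the class is prime to $q$, and zero otherwise. Let $\cC$ be an $\cL^A$-cell in the region $y<|n|^2\leq P$, where $P\leq X$. Then
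\begin{equation}\label{E:PNT}
\sum_{n\in\cC}\ell(n)=\frac{4\iota}\pi\int_\cC\frac{dn}{\log|n|^2}+O(P\cL^{-A}),
\end{equation}
where $\iota=1$ in the abelian case and $\iota=0$ in the cuspidal case. Note that $\cL\leq(\log P)^2$. The abelian case is Mitsui's theorem \cite{Mit}. In the cuspidal case, \cite[Theorem 1.1]{HT} states that $L(s,\pi\otimes\chi)\neq0$ for
\[
\Re s\geq1-c_{\pi,\ep}\bigl(C(\chi)(1+|\Im s|)\bigr)^{-\ep},
\]
for all unitary Hecke characters $\chi$, where $C(\chi)$ is the analytic conductor. We smooth the polar box at a scale which is a negative power of $\cL$, and expand in Hecke characters. Then \eqref{E:PNT} follows by the usual shift of contour. The formula remains true when $n$ is restricted to rough elements.

On $N<|z|^2\leq2N$, we have $\beta=\ell_I*\gamma$. Here $\ell_I$ is the restriction of $\ell$ to the rough ideals with norm in an interval $I\subset(y,X)$, and $\gamma$ is divisor bounded and supported on rough ideals. We apply \eqref{E:PNT} for each value $\fd$ of the variable of $\gamma$. For every $\cL^A$-cell $\cC$, this gives
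\begin{equation}\label{E:dens}
\sum_\cC\beta=\iota\int_\cC\rho_0(|z|^2)\,dz+O(N\cL^{-A}),
\end{equation}
where $\rho_0$ is supported on $(N,2N]$ and is given there by
\[
\rho_0(x)=\frac4\pi\sum_{\fd:\,x/\Nm\fd\in I}\frac{\gamma(\fd)}{\Nm\fd\,\log(x/\Nm\fd)}.
\]
In the cuspidal case, \eqref{E:dens} and Lemma \ref{L:U2} show that $\beta$ is uniform, and Proposition \ref{P:II} applies.

Assume that we are in the abelian case. The function $\rho_0$ has total variation $O(\cL^C)$. Let $\rho$ be obtained by smoothing it at the scale $N/y$. Then $\rho$ has total variation $O(\cL^C)$, and
\[
\int|\rho-\rho_0|\ll N\cL^C/y,\qquad x^k\rho^{(k)}(x)\ll_ky^k\cL^C.
\]
Let $\varrho\gg\cL^{-1}$ be the product of $1-1/\Nm\fp$ over the smooth primes $\fp$, and put $\beta^\sharp=\varrho^{-1}\rho\lambda_0$. For an $\cL^A$-cell $\cC$ in the disc $|z|^2\leq4N$, we have
\[
\sum_\cC\lambda_0=\varrho\int_\cC dz+O(N\cL^{-A}).
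\]
To see this, count the multiples of each smooth $\fd$ of norm $\leq X^\delta$ with an error $O(N^{1/2})$, and complete the sum over $\fd$ by Rankin's trick. Hence $\beta-\beta^\sharp$ satisfies (U1). It satisfies (U2) by Lemma \ref{L:U2} and Corollary \ref{C:spin}(1). So $\beta-\beta^\sharp$ is uniform, and Proposition \ref{P:II} applies to it. In $\langle\alpha*\beta^\sharp\rangle$, the variable of $\alpha$ has norm $O(X^{3/4-\eta})$. This sum is therefore negligible by Lemma \ref{L:lin}(1).
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
By \eqref{E:dec} and Lemmas \ref{L:lin} and \ref{L:bil}, the sum $\langle e^{\ell_3}\rangle$ is negligible. By Lemma \ref{L:exc}(2), we may omit the exceptional $n$ from it. The remaining $n$ have square-free norm, with at most four prime factors, all larger than $X^{1/4-2\eta}$. So $|e^{\ell_3}(n)|\leq16$. If $|n|^2$ is prime, then $e^{\ell_3}(n)=\lambda(n)$. Otherwise the least prime factor $p$ of $|n|^2$ lies in
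\[
(X^{1/4-2\eta},X^{1/4+\eta}]\cup(X^{1/2-\eta},CX^{1/2}].
\]

By \cite[Proposition 3.5]{FI}, the sequence of the numbers $a^2+b^4\leq x$ has the density function $g(p)=p^{-1}(1+\chi_{-4}(p)(1-p^{-1}))$, and its remainder terms for square-free moduli $d\leq D$ sum in absolute value to $O(D^{1/4}x^{9/16+\ep})$. For each $p$ as above, we sift the multiples of $p$ by the primes below $X^{1/20}$, using Selberg's sieve of level $X^{1/10}$. The remainder terms total $O(X^{3/20+9/16+\ep})$, which is negligible. Since $\sum_pg(p)\ll\eta$, the composite norms contribute $O(\eta B^3/\cL)$ for large $X$, with an implied constant independent of $\eta$. As $\eta$ is arbitrary, we conclude that
\[
\sum_{|n|^2\text{ prime}}\lambda(n)F(n)\ba(n)=o(B^3/\cL)
\]
for every $\Phi\in C_c^\infty(\mathfrak H)$.

Finally, take $0\leq\Phi\leq1$ supported in the open quarter disc $|\zeta|<1$, $0<\arg\zeta<\pi/2$. We can arrange that the points $(a/R,b/B)$ with $a,b>0$, $a^2+b^4\leq X$ and $\Phi((a+ib^2)/R)\neq1$ lie in finitely many fixed rectangles of total area at most $\ep$. In each rectangle, we count the pairs $(a,b)$ in residue classes modulo $d\leq X^{1/20}$ and apply Selberg's sieve. It shows that these rectangles contain $O(\ep B^3/\cL)$ elements of $\cP(X)$ for large $X$, with an absolute implied constant. The theorem follows.\qed

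\section{Applications}
We can now prove the results stated in the introduction.

\begin{cor}\label{C:A}
Theorem A holds.
\end{cor}
\begin{proof}
The first assertion follows from the cuspidal case of Theorem \ref{T:main} and \eqref{E:FI}. For the second, let $\pi$ be the base change to $K$ of the unitary representation generated by $f$ \cite{La}. It is cuspidal because $f$ does not have complex multiplication by $K$. It is tempered at the finite places by \cite{De,DS}. If $p=a^2+b^4$ is odd and prime to the level of $f$, then $\lambda_\pi(a+ib^2)=\lambda_f(p)$.
\end{proof}

Let $M/K$ be a finite Galois extension with group $G$, and let $G'$ be the commutator subgroup. By class field theory, there is a positive integer $q$ such that, for $n\in\cO$ prime to $q$, the Artin symbol of $(n)$ in $G/G'$ depends only on $n$ modulo $q$. Call a pair $(a,b)$ modulo $q$ \emph{admissible} if $a^2+b^4$ is prime to $q$. For a conjugacy class $S\subset G$, let $d(S)$ be the proportion of admissible pairs for which the Artin symbol of $(a+ib^2)$ is the coset $SG'$.

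\begin{cor}\label{C:Cheb}
Assume that $G$ has an abelian subgroup of index at most two. Then
\[
\lim_{x\to\infty}\frac{\#\{(a,b)\in\cP(x)\mid{\rm Frob}_{(a+ib^2)}\in S\}}{\#\cP(x)}=d(S)\frac{\#S}{\#G'}.
\]
\end{cor}
\begin{proof}
For $n$ prime to $q$, put $F(n)=1-d(S)$ if the Artin symbol of $(n)$ is $SG'$, and $F(n)=-d(S)$ otherwise. By the abelian case of Theorem \ref{T:main}, the Frobenius class lies in $SG'$ with density $d(S)$.

The class function $\one_S-(\#S/\#G')\one_{SG'}$ is orthogonal to the one-dimensional characters of $G$. The other irreducible characters are two-dimensional, and are induced from the abelian subgroup. By \cite[\S12]{JL}, each of them corresponds to a tempered cuspidal representation of $\GL_2(\A_K)$. By Theorem A, this class function has mean value zero on $\cP(x)$.
\end{proof}

\begin{cor}\label{C:B}
Theorem B holds.
\end{cor}
\begin{proof}
Let $H$ be the ring class field of $\Z[\sqrt{-n}]$. An odd prime $p\nmid n$ is of the form $u^2+nv^2$ if and only if it splits completely in $H$ \cite[Theorem 9.4]{Co}. For $p=a^2+b^4$, this means that $(a+ib^2)$ splits completely in $HK$. The group of $HK/K$ embeds in that of $H/\Q$, so Corollary \ref{C:Cheb} applies. The pair $(1,0)$ is admissible and has trivial Artin symbol. Hence $d(\{1\})>0$, which shows (1).

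Next, let $\chi$ be a primitive quadratic Dirichlet character whose conductor has an odd prime factor $l$. Separating the terms with $b=0$, we find that
\[
\sum_{a,b\bmod l}\js{a^2+b^4}l=(l-1)-(l-1)=0.
\]
By the Chinese remainder theorem, the abelian case of Theorem \ref{T:main} applies to $F(n)=\chi(|n|^2)$. So $\chi(p)=1$ for half of the primes $p=a^2+b^4$.

In (2), the Galois closure has group $S_3$, both over $\Q$ and after composition with $K$. Its sign character is a character $\chi$ as above. Hence $d(S)=1/2$ for each of the three classes, and (2) follows from Corollary \ref{C:Cheb}.

In (3), the character of the field of complex multiplication is also of this type. At the good inert primes, which have density $1/2$, we have $a_p(E)=0$. At the split primes, write $a_p(E)=2\sqrt p\cos\theta_p$ with $0\leq\theta_p\leq\pi$. For $k\geq1$, let $f_k$ be the newform of weight $k+1$ attached to the $k$-th power of the Hecke character of $E$. Apart from finitely many $p$, we have $\lambda_{f_k}(p)=2\cos k\theta_p$ for split $p$, and $\lambda_{f_k}(p)=0$ for inert $p$. A newform of weight at least two has complex multiplication by at most one field, so Theorem A applies to $f_k$. By Weyl's criterion, the angles $\theta_p$ are uniformly distributed in $[0,\pi]$. This shows (3).
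\end{proof}

\begin{thebibliography}{FoI}
\bibitem[BZ]{BZ} S. Baier and L. Zhao, \emph{On Hecke eigenvalues at Piatetski-Shapiro primes}, J. London Math. Soc. \textbf{81} (2010); arXiv:0808.1756.
\bibitem[Bl]{Bl} V. Blomer, \emph{Sums of Hecke eigenvalues over values of quadratic polynomials}, Int. Math. Res. Not. (2008); arXiv:0803.4301.
\bibitem[BH]{BH} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. \textbf{144} (2008).
\bibitem[Co]{Co} D. Cox, \emph{Primes of the form $x^2+ny^2$}, Wiley, 1989.
\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974).
\bibitem[DS]{DS} P. Deligne and J.-P. Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974).
\bibitem[FoI]{FoI} \'E. Fouvry and H. Iwaniec, \emph{Gaussian primes}, Acta Arith. \textbf{79} (1997).
\bibitem[FI]{FI} J. Friedlander and H. Iwaniec, \emph{The polynomial $X^2+Y^4$ captures its primes}, Ann. of Math. \textbf{148} (1998), 945--1040.
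\bibitem[HT]{HT} G. Harcos and J. Thorner, \emph{A new zero-free region for Rankin--Selberg $L$-functions}, J. reine angew. Math. (2025); arXiv:2303.16889.
\bibitem[Ha]{Ha} G. Harman, \emph{Prime-detecting sieves}, Princeton University Press, 2007.
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995).
\bibitem[HL]{HL} D. R. Heath-Brown and X. Li, \emph{Prime values of $a^2+p^4$}, Invent. Math. \textbf{208} (2017).
\bibitem[IT]{IT} A. Ichino and N. Templier, \emph{On the Vorono\u\i\ formula for ${\rm GL}(n)$}, Amer. J. Math. \textbf{135} (2013).
\bibitem[JL]{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on ${\rm GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.
\bibitem[Ju]{Ju} M. Jutila, \emph{Transformations of exponential sums}, Proceedings of the Amalfi Conference on Analytic Number Theory (1989), Univ. Salerno, 1992.
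\bibitem[Ke]{Ke} A. Kemarsky, \emph{A note on the Kirillov model for representations of ${\rm GL}_n(\mathbf C)$}, C. R. Math. Acad. Sci. Paris \textbf{353} (2015).
\bibitem[La]{La} R. P. Langlands, \emph{Base change for ${\rm GL}(2)$}, Ann. of Math. Studies 96, Princeton University Press, 1980.
\bibitem[Me]{Me} J. Merikoski, \emph{The polynomials $X^2+(Y^2+1)^2$ and $X^2+(Y^3+Z^3)^2$ also capture their primes}, arXiv:2112.03617.
\bibitem[Mil]{Mil} D. Milovic, \emph{The infinitude of $\mathbf Q(\sqrt{-p})$ with class number divisible by $16$}, Acta Arith. \textbf{178} (2017); arXiv:1502.00541.
\bibitem[Mit]{Mit} T. Mitsui, \emph{Generalized prime number theorem}, Jap. J. Math. \textbf{26} (1956).
\bibitem[Ne]{Ne} P. D. Nelson, \emph{Quadratic Hecke sums and mass equidistribution}, arXiv:2001.08704.
\bibitem[TT]{TT} N. Templier and J. Tsimerman, \emph{Non-split sums of coefficients of ${\rm GL}(2)$-automorphic forms}, Israel J. Math. \textbf{195} (2013).
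\bibitem[Wo]{Wo} K. Woo, \emph{Sums of Hecke eigenvalues along polynomial sequences and base change for ${\rm GL}(2)$}, arXiv:2604.18923.
\bibitem[Xi]{Xi} S. Y. Xiao, \emph{Prime values of $f(a,b^2)$ and $f(a,p^2)$, $f$ quadratic}, Algebra Number Theory \textbf{18} (2024).
\end{thebibliography}

\end{document}
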